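\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Diophantine exponents of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how well almost every point of a projective variety, over any completion of a number field, is approximated by rational points of the variety. We bound the exponent of approximation by an invariant built from the slopes of the tangent bundle. We show that the bound is attained on every homogeneous variety of a connected linear algebraic group with connected stabilizers, and on a class of cubic surfaces which includes the Fermat surface. The proofs use Vojta's height inequality, a proof of which was recently announced by OpenAI.
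\end{abstract}

\maketitle

\section{Introduction}

The first question of metric Diophantine approximation is how well a typical point can be approximated. In $\R^n$ it is answered by the theorems of Dirichlet and Khintchine: for almost every $x$, the inequality $|x-p/q|<q^{-\tau}$ has infinitely many solutions exactly when $\tau\le (n+1)/n$. Choi and Vaaler \cite{CV} carried Dirichlet's theorem over to projective space at any place of a number field. Ghosh and Haynes \cite{GH} did the same for Khintchine's theorem at any place of $\Q$.

Lang \cite{Lang} asked for such a theory on other varieties, especially homogeneous ones, with the approximating points on the variety itself. The exponent is known for spheres and quadrics \cite{KM,FKMS2}, and for flag varieties with their Carnot--Carath\'eodory metrics \cite{dS}. For homogeneous varieties of semisimple groups, Ghosh, Gorodnik and Nevo \cite{GGN1,GGN2} proved upper and lower bounds. These agree in certain cases with tempered automorphic spectrum, but not in general (see also \cite{JK}). For arbitrary nondegenerate manifolds there is an upper bound depending only on the dimension and codimension \cite{FKMS1}; for a surface in $\R^3$ it is $1$. In this paper we give a geometric upper bound for the exponent of every variety, and we prove that it is the true value in Lang's problem for all connected linear groups and all connected stabilizers.\\

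Let $k$ be a number field. For each place $w$ let $|\cdot|_w$ be the modulus of the completion $k_w$, so that the product formula holds. Extend it to vectors using the maximum norm at finite places and the Euclidean norm at infinite places. Fix a place $v$. The projective distance and the height are
\[
\delta_v(x,y)=\frac{|x\wedge y|_v}{|x|_v|y|_v},\qquad H(y)=\prod_w|y|_w,\qquad h=\log H .
\]
Both $\delta_v$ and $H$ are the $[k:\Q]$-th powers of those in \cite{CV,GH}, which does not affect exponents.

Let $X$ be a smooth, geometrically irreducible projective variety over $k$, of dimension $n\ge1$. ``Almost every'' refers to Haar measure in local coordinates on $X(k_v)$; a ball of radius $r$ has measure $\asymp r^n$. Let $L$ be a big line bundle on $X$, with Weil height $H_L=e^{h_L}$. The \emph{Diophantine exponent} $\omega_v(x)$ of $x\in X(k_v)$ is the supremum of the $\tau\ge 0$ for which some sequence of distinct points $y\in X(k)$ tends to $x$ and satisfies
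\[
\delta_v(x,y)\le H_L(y)^{-\tau}.
\]
We put $\omega_v(x)=0$ if there is no such sequence.

Let $N^1(X)_\R$ be the real span of the divisors over $k$ modulo numerical equivalence. A linear form $\alpha$ on it is a \emph{movable class} if it is nonnegative on effective divisors. The movable classes with $\alpha(L)=1$ form a compact set $\cM$. Define
\begin{equation}\label{sigma}
\mu_{\min}(\alpha)=\inf_{Q}\frac{\alpha(\det Q)}{\rk Q},\qquad
\sigma(X,L)=\max\Big\{0,\ \sup_{\alpha\in\cM}\mu_{\min}(\alpha)\Big\},
\end{equation}
where $Q$ runs over the nonzero torsion-free quotients of the tangent bundle $T_X$. For example $\sigma(\p^n,\mathcal O(1))=(n+1)/n$.\\

Our arithmetic input is the following inequality, conjectured by Vojta \cite[Conjecture 2.3]{Vojta}. Write $q_w$ for the size of the residue field at $w$. Let $N^{(1)}(D,y)$ be the sum of $\log q_w$ over the finite places at which $y$ meets $D$ in a fixed integral model.

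\begin{theorem}[{\cite[Theorem A]{OAI}}]\label{vojta}
Let $Y$ be a smooth projective variety over $k$, let $D$ be a simple normal crossings divisor on $Y$, possibly empty, and let $\eps>0$. Then for all $y\in Y(k)$ outside a proper closed subset,
\[
h_{K_Y+D}(y)\le N^{(1)}(D,y)+\eps h(y)+O(1).
\]
\end{theorem}

\noindent This is the rational point case of the statement as reproduced in \cite[Theorem 2.2]{JOP}. The source is a very recent preprint, and a formal verification is reported in \cite[Appendix A]{TTT}. Both of our theorems depend on it. The first holds for every variety.

\begin{theorem}\label{thm1}
For almost every $x\in X(k_v)$ we have $\omega_v(x)\le\sigma(X,L)$.
\end{theorem}

\noindent The second shows that the bound is exact on homogeneous varieties, in the uniform sense of Dirichlet's theorem.

\begin{theorem}\label{thm2}
Suppose that a connected linear algebraic group $G$ over $k$ acts on $X$ with a dense orbit $X^\circ$ whose stabilizers are connected. Then for almost every $x$ in the closure of $X(k)$ in $X(k_v)$,
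\[
\omega_v(x)=\sigma(X,L).
\]
Moreover, for almost every such $x$, every $0<\tau<\sigma(X,L)$ and all sufficiently large $T$, there is $y\in X(k)$ with $H_L(y)\le T$ and $\delta_v(x,y)\le T^{-\tau}$.
\end{theorem}

\noindent Neither the group nor the stabilizer need be reductive or split. The theorem covers any orbit with connected stabilizers in an affine or projective representation, with its usual height: take for $X$ an equivariant resolution of the projective closure, and for $L$ the pullback of $\mathcal O(1)$.

Let $a(X,L)=\max_{\alpha\in\cM}\alpha(-K_X)$ be the exponent in the Batyrev--Manin conjecture on counting rational points. The pigeonhole principle suggests that the Diophantine exponent is $a(X,L)/n$. This can be too large: for $\mathcal O(1,2)$ on $\p^1\times\p^1$ it equals $1$, while $\sigma=2/3$.

\begin{Cor}\label{cor}\leavevmode
\begin{enumerate}
\item If $X$ is not geometrically rationally connected, then $\omega_v(x)=0$ for almost every $x$.
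\item In Theorem \ref{thm2}, suppose that the stabilizer of a point of $X^\circ(k)$ acts irreducibly over $k$ on its tangent space. Then the exponent is $a(X,L)/n$.
\item Let $X\subset\p^3$ be a smooth cubic surface containing two disjoint lines whose union is defined over $k$, and let $L=\mathcal O(1)$. Then $\omega_v(x)=1/2$ for almost every $x\in X(k_v)$. This applies to $x_0^3+x_1^3+x_2^3+x_3^3=0$ over $\Q$.
\end{enumerate}
\end{Cor}

\noindent We determine exponents only. We do not prove a zero-one law at the critical exponent, and we do not treat $S$-integral points.

Theorem \ref{vojta} is applied to clusters of nearby points, viewed as single points of a high power of the variety. This extends the repulsion argument of McKinnon \cite{McK}. High powers are used in related ways in \cite{JOP}, for the projective line, and in \cite{ZZ}. The tangent spaces of rational points were studied as lattices by Peyre \cite{Peyre}. For Theorem \ref{thm2} we build rational points by prescribing contacts with the boundary at many random primes, and we control the resulting lattices by a device of the kind used by Eskin and Margulis \cite{EM}. Such contacts also underlie the recent work \cite{TTT} on Manin's conjecture.

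\section{Rational points in small boxes}

\subsection{Basic setup}
Every vector bundle on a projective $k$-variety will carry an adelic metric. This is a family of continuous norms $\|\cdot\|_w$, homogeneous for $|\cdot|_w$, which are Hermitian at infinite places, ultrametric at finite places, and given by an integral model at almost all places. A morphism of bundles has bounded norm at each place, and norm at most $1$ at almost all places.

Let $V$ be a $k$-vector space with such norms, for instance the fibre of a bundle at a rational point. Put $H(u)=\prod_w\|u\|_w$. The height $H(W)$ of a subspace is the height of the wedge product of a basis. Thus $H(T_yY)\asymp e^{h_{K_Y}(y)}$ for a smooth projective $Y$. We have the standard inequality
\begin{equation}\label{submod}
H(W+W')H(W\cap W')\le H(W)H(W').
\end{equation}
By the adelic form of Minkowski's second theorem \cite{BV}, $V$ has a basis with $\prod_iH(u_i)\asymp H(V)$. We call it \emph{reduced}. For a reduced basis, the numbers $c_w=\|\bigwedge_i u_i\|_w/\prod_i\|u_i\|_w$ and the dual basis satisfy
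\begin{equation}\label{reduced}
c_w\le1,\qquad \prod_wc_w\gg1,\qquad \|u_i^*\|_w\|u_i\|_w\le c_w^{-1}.
\end{equation}

Throughout this section $Y$ is a smooth projective variety of dimension $d$. We first rewrite Theorem \ref{vojta} in terms of differential forms.

\begin{Prop}\label{form prop}
Let $D$ be a simple normal crossings divisor on $Y$, and let $g_1,\dots,g_d$ be a transcendence basis of $k(Y)$. Regard $\theta=dg_1\wedge\dots\wedge dg_d$ as a rational section of $K_Y+D$. Given $\eps>0$, for all $y\in Y(k)$ outside a proper closed subset,
\[
\sum_{w\ne v}\log\|\theta(y)\|_w+\sum_{i=1}^d\log|g_i(y)|_v+N^{(1)}(D,y)\ge-\eps h(y)-O(1).
\]
\end{Prop}

\begin{proof}
Choose a smooth projective birational model $Y'\to Y$ on which the preimage of $D$, together with the zeros and poles of the $g_i$, forms a simple normal crossings divisor $D_1+D_2$. Here $D_1$ is the reduced preimage of $D$. Outside a proper closed subset, heights on $Y'$ are $O(1+h(y))$.

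Let $\lambda$ be the local height of $D_2$ at $v$. Then $N^{(1)}(D_2,\cdot)\le h_{D_2}-\lambda+O(1)$, so Theorem \ref{vojta} gives
\[
h_{K_{Y'}+D_1}(y)+\lambda(y)\le N^{(1)}(D,y)+\eps h(y)+O(1).
\]
The first term is $-\sum_w\log\|\theta(y)\|_w'$, where $\|\cdot\|'_w$ are the norms on $K_{Y'}+D_1$. Logarithmic forms pull back to logarithmic forms, so $\prod_{w\ne v}\|\theta\|'_w\ll\prod_{w\ne v}\|\theta\|_w$. Also $\theta/\prod_i g_i$ is a regular section of $K_{Y'}+D_1+D_2$, so $\|\theta\|'_v\ll e^{\lambda}\prod_i|g_i|_v$. These two bounds give the result.
\end{proof}

\subsection{A gap principle}
Fix $f_1,\dots,f_d\in k(Y)$, and a compact set $\cK\subset Y(k_v)$ contained in the locus where they define an \'etale map. Fix $C\ge1$. Let $T$ be large, and let $\rho=(\rho_1,\dots,\rho_d)$ with $T^{-C}\le\rho_i\le1$. A \emph{$\rho$-cluster} is a set $Z\subset Y(k)\cap\cK$ such that
\[
H(y)\le T^C\quad\text{and}\quad |f_i(y)-f_i(y')|_v\le\rho_i\qquad(y,y'\in Z,\ 1\le i\le d).
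\]
We write $H_\rho$ for heights in $T_yY$ and in its dual after the norm at $v$ is replaced by
\[
\|u\|_{v,\rho}=\max_i|df_i(u)|_v/\rho_i ,
\]
or by the comparable Hermitian norm if $v$ is infinite.

\begin{Prop}\label{gap prop}
Let $\eps>0$. Let $Z$ be a $\rho$-cluster such that $H_\rho(u)\ge T^\eps$ for every $y\in Z$ and every nonzero $u\in T_yY$. Then $\#Z\ll1$, uniformly in $T$ and $\rho$.
\end{Prop}

\begin{proof}
Fix an integer $m>(dC+1)/\eps$. Let $\Sigma(T_0)\subset Y^m(k)$ be the union of the sets $Z^m$, over all $T\ge T_0$ and all $\rho$ and $Z$ as in the statement. The Zariski closure of $\Sigma(T_0)$ decreases with $T_0$, so it is eventually equal to a fixed closed set $\Sigma$. We claim that $\dim\Sigma<m$.

Suppose that $W$ is a component of $\Sigma$ of dimension $s\ge m$. Consider the functions
\[
g_{1,i}=f_i(y_1),\qquad g_{j,i}=f_i(y_j)-f_i(y_1)\quad(2\le j\le m).
\]
For a set $J$ of $s$ pairs $(j,i)$, let $\theta_J$ be the wedge product of the corresponding $dg_{j,i}$ on $W$, and let $\rho_J$ be the product of the corresponding $\rho_i$. On $Z^m$ we have $\prod_J|g_{j,i}|_v\ll T^{dC}\rho_J$. Apply Proposition \ref{form prop}, with $D$ empty, on a resolution $W'$ of $W$. Outside a proper closed subset of $W$ we obtain
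\[
\rho_J\prod_{w\ne v}\|\theta_J\|_w\gg T^{-dC-1}
\]
for every $J$ with $\theta_J\neq0$. Choose a tuple $\mathbf y\in Z^m\cap W$ outside this subset, over which $W'\to W$ is an isomorphism. This can be done with $T$ arbitrarily large.

Give $T_{\mathbf y}W\subset\bigoplus_jT_{y_j}Y$ the induced norms, and let $\Omega$ be the wedge product of a basis. For some $J$ we have $\|\Omega\|_{v,\rho}\asymp|\theta_J(\Omega)|_v/\rho_J$. Since the differential of $W'\to Y^m$ is a morphism of bundles,
\[
\prod_{w\ne v}\|\Omega\|_w\ll\prod_{w\ne v}\frac{|\theta_J(\Omega)|_w}{\|\theta_J\|_w}.
\]
The product formula now gives $H_\rho(T_{\mathbf y}W)\ll T^{dC+1}$. A reduced basis therefore contains a vector of height $\ll T^{(dC+1)/m}$. Any nonzero component of this vector contradicts the hypothesis. This proves the claim.

Finally, a closed subset of $Y^m$ of bounded degree and of dimension less than $m$ contains $Z^m$ only if $\#Z$ is bounded. This is clear for $m=1$. In general, a fibre of the first projection which has dimension $m-1$ contains a component of the set. So if $\#Z$ is large, some point of $Z$ has a fibre of dimension less than $m-1$. That fibre has bounded degree and contains $Z^{m-1}$, and we conclude by induction.
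\end{proof}

\subsection{Counting}
The next proposition bounds a cluster by the reciprocal of the height of its tangent spaces.

\begin{Prop}\label{count prop}
Let $\eps>0$ and $\Delta>0$. Let $Z$ be a $\rho$-cluster such that, for every $y\in Z$, we have $H_\rho(T_yY)\ge\Delta^{-1}$ and $H_\rho(\xi)\ge T^{-\eps}$ for all nonzero $\xi\in T_y^*Y$. Then $\#Z\ll T^{3d\eps}\Delta$.
\end{Prop}

\begin{proof}
Fix $y\in Z$ and a basis $u_1,\dots,u_d$ of $T_yY$ which is reduced for $H_\rho$. Scale it so that $\prod_{w\ne v}\|u_i\|_w\asymp1$, and order it so that the numbers $\lambda_i=\|u_i\|_{v,\rho}$ increase. By \eqref{reduced} and the hypothesis on cotangent vectors, $\lambda_i\ll T^\eps$. Also $\prod_i\lambda_i\asymp H_\rho(T_yY)\ge T^{-O(1)}$, so $\lambda_i\ge T^{-O(1)}$.

Choose $r_j,l_i\in k_v$ with $|r_j|_v\asymp\rho_j$ and $|l_i|_v\asymp\lambda_i$. The matrix $M$ with entries $M_{ji}=df_j(u_i)/(r_jl_i)$ is bounded, and $|\det M|_v\asymp1$ by \eqref{reduced}. By repeated Laplace expansion we may renumber the $f_j$ so that all its leading principal minors have size $\asymp1$. Then $M=M_-M_+$, where $M_-$ is bounded, lower triangular and unipotent, and $M_+$ is upper triangular with diagonal entries of size $\asymp1$.

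Let $u=b_1u_1+\dots+b_tu_t$ with $b_i\in k$ and $b_t\ne0$. With $\Lambda=\operatorname{diag}(l_i)$ we have
\[
\Big(\frac{df_j(u)}{r_jl_j}\Big)_j=(\Lambda^{-1}M_-\Lambda)(\Lambda^{-1}M_+\Lambda)\,b .
\]
The first factor and its inverse are bounded, because the $\lambda_i$ increase. The second factor is upper triangular. Hence this vector has norm $\gg|b_t|_v$. On the other hand \eqref{reduced} gives $\prod_{w\ne v}\|u\|_w\gg\prod_{w\ne v}|b_t|_w$. So if $\rho'_j$ is a power of $2$ comparable to $\rho_j\lambda_jT^{-2\eps}$, then $H_{\rho'}(u)\gg T^{2\eps}$ for every nonzero $u\in T_yY$.

As $y$ varies, $\rho'$ takes $O((\log T)^d)$ values. The points with a given $\rho'$ can be divided into $O(\prod_j\rho_j/\rho_j')=O(T^{2d\eps}\Delta)$ sets which are $\rho'$-clusters, with a larger $C$. Proposition \ref{gap prop} applies to each of them.
\end{proof}

\section{Projective extremality theorem}

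\subsection{Fibrations}
Fix $\tau>\sigma(X,L)$. For a dominant rational map $f:X\dashrightarrow Y$ put $r_f=\dim Y$ and $M_f=\det(T_X/\ker df)$, where $\ker df$ is taken saturated.

We use two facts about slopes for a movable class. Harder--Narasimhan filtrations exist, are unique, and are compatible with tensor products \cite{GKP}. A foliation whose minimal slope is positive is the kernel of the differential of a rational map, and its general leaves have rationally connected closures \cite[Theorem 1.1]{CP}. We extend $\alpha\in\cM$ to geometric divisors by averaging over conjugates. By uniqueness the filtration is then defined over $k$, and so is the field of first integrals of any of its terms.

\begin{Prop}\label{fib prop}
There are $0<\eta<\tau/2$ and finitely many dominant rational maps $f$ from $X$, with $r_f\ge1$, such that every $y\in X(k)$ outside a proper closed subset satisfies
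\[
h_{M_f}(y)\le r_f(\tau-2\eta)h_L(y)
\]
for at least one of them.
\end{Prop}

\begin{proof}
Let $\alpha\in\cM$, and let $F\subset T_X$ be the part of the Harder--Narasimhan filtration with slopes at least $\tau$. Then $F\ne T_X$, and all slopes of $T_X/F$ are less than $\tau$. The map $\bigwedge^2F\to T_X/F$ induced by the Lie bracket vanishes, since its source has slopes at least $2\tau$. Hence $F=\ker df$ for some $f$, which is the identity if $F=0$, and $\alpha(M_f)<r_f\tau$. By compactness of $\cM$ we can choose $\eta$ and finitely many maps so that every $\alpha\in\cM$ satisfies $\alpha(M_f)<r_f(\tau-2\eta)$ for one of them.

Suppose that the points violating the conclusion are Zariski dense. Then they contain a sequence which leaves every proper closed subset. Along it $h_L\to\infty$, and $h_M/h_L$ is bounded for every line bundle $M$. This ratio tends to $0$ if $M$ is numerically trivial, and has nonnegative lower limit if $M$ is effective. Its limit along a subsequence therefore defines a class $\alpha\in\cM$. This class has $\alpha(M_f)\ge r_f(\tau-2\eta)$ for all of our maps, a contradiction.
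\end{proof}

\subsection{A simplex lemma}
The classical simplex lemma confines the rational points of bounded height in a small ball to a hyperplane. Here is its replacement.

\begin{Prop}\label{simplex prop}
Let $f$ be one of the maps above and let $r=r_f$. There are a dense open set $X_0\subset X$ and a smooth morphism $\phi$ from $X_0$ to affine $r$-space with the following property. Let $\cK\subset X_0(k_v)$ be compact, let $T$ be large, and let $B$ be a ball of radius $T^{-(\tau-\eta)}$. Let $Z$ be the set of $y\in X(k)\cap\cK\cap B$ with
\[
H_L(y)\le T,\qquad h_{M_f}(y)\le r(\tau-2\eta)\log T .
\]
Then $\phi(Z)$ lies in a hypersurface whose degree is bounded independently of $T$ and $B$.
\end{Prop}

\begin{proof}
By weak toroidalization \cite[Theorem 1.1]{ADK}, we can represent $f$ by a toroidal morphism $(X',D')\to(Y,D)$. Here $X'$ and $Y$ are smooth and projective, $D'$ and $D$ have simple normal crossings, and $X'\to X$ is a birational morphism. In particular $f^*\Omega_Y(\log D)$ is a subbundle of $\Omega_{X'}(\log D')$.

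Let $E$ be the reduced preimage of $D$. At the generic point of a component of $E$, this subbundle contains a form $d\log t$ with nonzero residue, where $t$ is a local equation of a component of $D$. Complete it to a basis with forms of residue zero. The wedge product of this basis generates $f^*(K_Y+D)$ and has nonzero residue. Now the pullback of $M_f^{-1}\subset\Omega_X^r$ lies in the line subbundle $f^*(K_Y+D)$ and consists of regular forms. It therefore lies in $f^*(K_Y+D)-E$. Since $N^{(1)}(D,f(y))\le h_E(y)+O(1)$, we obtain
\begin{equation}\label{ram}
N^{(1)}(D,f(y))-h_{K_Y+D}(f(y))\le h_{M_f}(y)+O(1)
\end{equation}
on a dense open set $X_0$.

Let $\phi=(\phi_1,\dots,\phi_r)$ be a transcendence basis of $k(Y)$. Shrink $X_0$ so that $f$ is defined on it and avoids $D$, $\phi$ is regular on its image, the induced map $\phi$ on $X_0$ is smooth, and $h(f(y))\ll1+|h_L(y)|$ with $h_L$ bounded below. The form $\theta_0=d\phi_1\wedge\dots\wedge d\phi_r$ has norm $\asymp1$ at $v$ on $f(\cK)$. So $\sum_{w\ne v}\log\|\theta_0\|_w=-h_{K_Y+D}+O(1)$ there.

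Fix $m$ with $m\eta>\tau+2$. Apply Proposition \ref{form prop} to $Y^m$, to the sum of the pullbacks of $D$, and to the functions $\phi_i(z_1)$ and $\phi_i(z_j)-\phi_i(z_1)$ for $j\ge2$. The form $\theta$ is the product of the $m$ copies of $\theta_0$. By \eqref{ram}, at a point of $f(Z)^m$ the left side of the resulting inequality is at most
\[
\big(mr(\tau-2\eta)-(m-1)r(\tau-\eta)\big)\log T+O(1)\le-2\log T+O(1).
\]
For small $\eps$ the right side is at least $-\log T-O(1)$. So for large $T$ all of $f(Z)^m$ lies in the exceptional set, and a fixed nonzero polynomial vanishes on $\phi(Z)^m$. Substitute points of $\phi(Z)$ into its blocks of variables, one block at a time, for as long as it can be kept nonzero. When this is no longer possible, one of its coefficients is a nonzero polynomial in the next block which vanishes on $\phi(Z)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
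Choose a dense open set $X_0$ on which Propositions \ref{fib prop} and \ref{simplex prop} hold for all of the maps $f$, and on which $H_L$ has the Northcott property. Let $\cK\subset X_0(k_v)$ be compact. Suppose that $x$ is an interior point of $\cK$ with $\omega_v(x)>\tau$. Then for infinitely many $T=2^j$, the point $x$ belongs to the set $E_T$ of points of $\cK$ within $O(T^{-\tau})$ of some $y\in X(k)\cap\cK$ with $H_L(y)\le T$.

Cover $\cK$, with bounded overlap, by balls whose radius is a small multiple of $T^{-(\tau-\eta)}$. If $x\in E_T$ lies in such a ball, then for one of the maps $f$ the point $\phi(x)$ is within $O(T^{-\tau})$ of the hypersurface of Proposition \ref{simplex prop}. Rescale the image of the ball to unit size, and normalize the equation of the hypersurface to have norm $1$. Its value at $\phi(x)$ is then $O(T^{-\eta})$.

A polynomial of norm $1$ and bounded degree is at most $\epsilon$ in absolute value on a proportion $O(\epsilon^c)$ of the unit ball, for some $c>0$ (see \cite{KT}). Since $\phi$ is a submersion, $E_T$ has measure $O(T^{-c\eta})$. The Borel--Cantelli lemma shows that $\omega_v\le\tau$ almost everywhere, and we let $\tau$ decrease to $\sigma(X,L)$. \qed

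\section{Projective Dirichlet theorem}

\subsection{Basic setup}
We turn to Theorem \ref{thm2}. We may assume that $\sigma(X,L)>0$ and that $X^\circ(k)$ is nonempty. Fix $\alpha\in\cM$ with $\tau:=\mu_{\min}(\alpha)>0$. Fix $x_0\in X^\circ(k)$, let $G_0$ be its stabilizer, and let $\fg_0\subset\fg$ be the Lie algebras. Put $d=\dim G$.

Embed $G$ in some $\mathrm{SL}_N$, and write $\|g\|_w$ for the matrix norm. Take the closure of the graph of $g\mapsto gx_0$ in $\p(\mathrm{Mat}_N\oplus k)\times X$, and resolve it equivariantly. We obtain a smooth projective variety $Y\supset G$ and a morphism $\pi:Y\to X$. The left action of $G$ and the right action of $G_0$ extend to $Y$. The boundary $Y\setminus G$ has simple normal crossings, and we denote its $k$-irreducible components by $D_i$. They span $\Pic(Y)_\Q$, because $\Pic(G)$ is finite. The generic fibre of $\pi$ is geometrically integral, because $G_0$ is connected.

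Let $\A$ be the ring of adeles of $k$, and fix a finite place $\ell\ne v$. We need the following consequence of reduction theory.

\begin{Prop}\label{red prop}
There are a representation $V_0$ of $G$ over $k$ and a compact set $\Omega\subset G(\A)$ with the following property. Suppose that $R\ge2$, that $\gamma\in G(\A)$, and that $\prod_w\|\gamma_w\xi\|_w\ge R^{-1}$ for all nonzero $\xi\in V_0$. Then $\gamma\in\Omega a\Omega\, G(k)$ for some $a\in G(k_\ell)$ with $\|a\|_\ell\le R^{O(1)}$.
\end{Prop}

\begin{proof}
Let $B$ be a minimal parabolic $k$-subgroup. By reduction theory \cite{Godement} for the reductive quotient of $G$, we can write $\gamma=\omega bg$. Here $\omega$ lies in a fixed compact set, $g\in G(k)$, and $b\in B(\A)$ is an element on which the adelic absolute values of the positive roots are bounded above. Moreover $B(\A)^1/B(k)$ is compact, where $B(\A)^1$ is the common kernel of the absolute values of the $k$-characters.

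For each standard maximal parabolic $k$-subgroup of the reductive quotient, take the top exterior power of the Lie algebra of its unipotent radical. This is a line in a representation of $G$, on which $B$ acts by a sum $\chi$ of positive roots. Let $V_0$ be the sum of these representations, of a basis of the $k$-characters of $G$, and of their inverses.

Apply the hypothesis to $g^{-1}\xi$, where $\xi$ spans one of these lines. It gives $R^{-1}\ll|\chi(b)|\ll1$. Similarly $R^{-1}\ll|\chi(b)|\ll R$ for the chosen characters of $G$. Together these characters generate a subgroup of finite index in the $k$-characters of $B$. So a maximal $k$-split torus of $B$ has a $k_\ell$-point $a$ with $\|a\|_\ell\le R^{O(1)}$ and $|\chi(a^{-1}b)|\asymp1$ for all of them. Then $a^{-1}b$ lies in a fixed compact set modulo $B(k)$.
\end{proof}

Let $V_1\subset\fg^*$ be the annihilator of $\fg_0$. We regard the elements of $V_0$ and $V_1$ as rational sections of vector bundles on $Y$. A vector $\xi\in V_0$ gives the section $\xi(g)=g\xi$ of a trivial bundle. A vector $\xi\in V_1$ gives a left-invariant differential form, and these forms span $\pi^*\Omega_X$ over $G$.

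For a subspace $W$ of $V_0$ or $V_1$, let $s_W$ be the wedge product of a basis. It has no zeros or poles on $G$. Let $e_i(W)$ be its order of vanishing along $D_i$. Each $e_i$ takes finitely many values, and the local form of \eqref{submod} gives
\begin{equation}\label{supermod}
e_i(W+W')+e_i(W\cap W')\ge e_i(W)+e_i(W').
\end{equation}

\subsection{Lifting the movable class}
Put $\tau_0=0$ and $\tau_1=\tau$.

\begin{Prop}\label{lift prop}
There is a linear form $\beta$ on $\Pic(Y)_\R$ with $\beta(\pi^*L)=1$ and $\beta_i:=\beta(D_i)\ge0$, such that for $\nu=0,1$ and all subspaces $W\subset V_\nu$,
\begin{equation}\label{semistable}
\sum_i\beta_ie_i(W)\le-\tau_\nu\dim W .
\end{equation}
\end{Prop}

\begin{proof}
Call a prime divisor of $Y$ \emph{bad} if $\pi$ is not smooth at its generic point. Bad divisors are among the $D_i$, and they do not dominate $X$.

We first show that every prime divisor $\Gamma$ of $X$ is dominated by a prime divisor which is not bad. Let $t$ be a local equation of $\Gamma$, and let $F$ be an algebraic closure of $k(\Gamma)$. Embedding the local ring of $\Gamma$ in $F[[t]]$ gives a point of $X^\circ$ over $F((t))$. Its fibre in $G$ is a torsor under the connected group $G_0$, so it has an $F((t))$-point by Steinberg's theorem \cite[Theorem 1.9]{Steinberg}. This extends to an $F[[t]]$-point of $Y$, along which $\pi^*\Gamma$ has order one. So $\pi^*\Gamma$ has a component of multiplicity one which dominates $\Gamma$. That component is not bad.

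Let $M$ be a divisor on $X$. Suppose that $\pi^*M$, plus a combination of bad divisors, plus the divisor of a rational function, is effective. The function is regular on the generic fibre, so it comes from $X$. By the previous paragraph, $M$ is then linearly equivalent to an effective divisor.

Let $\mathcal C\subset\Pic(Y)_\R$ be the cone generated by the $D_i$, the negatives of the bad $D_i$, and the classes $-\sum_ie_i(W)D_i$ for $W\subset V_0$. These last classes are finite in number. They are effective, as one sees from the divisor of a nonzero coordinate of $s_W$. Thus $\mathcal C$ is a rational polyhedral cone, and we have shown that $\alpha(M)\ge0$ whenever $\pi^*M\in\mathcal C$. By Farkas' lemma there is a linear form $\beta$ which is nonnegative on $\mathcal C$ and satisfies $\beta\circ\pi^*=\alpha$. It vanishes on bad divisors, and it satisfies \eqref{semistable} for $\nu=0$.

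Now consider $\sum_i\beta_ie_i(W)+\tau\dim W$ as a function of $W\subset V_1$. By \eqref{supermod}, a sum of two subspaces which maximize it also maximizes it. The largest such subspace is stable under $G_0(k)$, because right translations preserve each $D_i$. Since $G_0(k)$ is Zariski dense in $G_0$, it is enough to prove \eqref{semistable} for a nonzero $G_0$-stable $W$.

Such a $W$ defines a $G$-invariant subbundle of $\Omega_{X^\circ}$, which extends to a saturated subsheaf $\mathcal W\subset\Omega_X$. Let $Q$ be the quotient of $T_X$ by its annihilator, so that $\det Q=-\det\mathcal W$. The map $\pi^*\det\mathcal W\to\bigwedge^{\dim W}\Omega_Y$ has no zeros on $G$. If $D_i$ is not bad, then $\pi(D_i)$ has codimension at most one, and so the map does not vanish along $D_i$ either. Hence $\sum_ie_i(W)D_i$ and $\pi^*\det\mathcal W$ differ by bad divisors, and
\[
\sum_i\beta_ie_i(W)=-\alpha(\det Q)\le-\tau\dim W.\qedhere
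\]
\end{proof}

\subsection{Random adeles}
Fix a large finite set $S$ of places, containing $v$, $\ell$ and the infinite places. Outside $S$ we assume that $G$, $Y$, the $D_i$ and the action of $G$ have smooth models, that all norms come from these models, and that $\Omega$ projects into $K_w=G(O_w)$. Then $\|\xi(g)\|_w$ depends only on the coset $K_wg$, for $\xi\in V_\nu$ and $w\notin S$. Fix a finite extension $k'$ of $k$ over which the geometric components of all the $D_i$ are defined.

Suppose that $w\notin S$ splits completely in $k'$. Let $\Gamma_i(w)$ be the set of $g\in G(k_w)\subset Y(O_w)$ which meet $D_i$ with multiplicity one and meet no other boundary component. This set is left $K_w$-invariant. It has measure $\asymp q_w^{-1}$ for the standard measure on $Y(O_w)$, in which residue discs have measure $q_w^{-d}$.

Fix an integer $m\ge1$, let $P$ be large in terms of $m$, and put $T=P^m$. We construct $\gamma\in G(\A)$ in $m$ independent rounds. In each round, for each $i$ with $\beta_i>0$, choose a place $w$ uniformly among those which split completely in $k'$ and satisfy $P^{\beta_i}\le q_w\le2P^{\beta_i}$. There are $\gg P^{\beta_i}/\log P$ of them. Then choose $\gamma_w$ uniformly in $\Gamma_i(w)$. At all other places $\gamma_w$ is the identity $1$. We abandon the construction if a place is repeated, which has probability $o(1)$ as $P\to\infty$.

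In the next two propositions, the constants in $P^{O(1)}$ and $O(\log P)$ do not depend on $m$.

\begin{Prop}\label{random prop}
With probability $1-o(1)$ we have
\[
\prod_w\|\xi(\gamma_w)\|_w\ge T^{\tau_\nu}P^{-O(1)}
\]
for $\nu=0,1$ and all nonzero $\xi\in V_\nu$.
\end{Prop}

\begin{proof}
Fix $\nu$. For $W\subset V_\nu$, let $H_j(W)=\prod_w\|s_W(\gamma_w)\|_w$, computed with the adele obtained after $j$ rounds. The sections in $V_\nu$ and their wedge products have bounded orders along the boundary, and they are independent on the model of $G$. So one round changes $H_j(W)$ by a factor between $P^{-O(1)}$ and $P^{O(1)}$, for all $W$ at once.

Suppose that $W$ is given and $H_0(W)\le P^{O(m)}$. We claim that a random choice of $w$ and $\gamma_w\in\Gamma_i(w)$ satisfies
\begin{equation}\label{generic}
\|s_W(\gamma_w)\|_w=q_w^{-e_i(W)}\|s_W(1)\|_w
\end{equation}
with probability $1-o(1)$, uniformly in $W$.

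To see this, normalize $s_W$ so that one Pl\"ucker coordinate is $1$. Work on a fixed affine neighbourhood of the generic point of $D_i$, on which the bundle is trivial and $D_i$ has an equation $t$. The section $t^{-e_i(W)}s_W$ lies in a fixed finite-dimensional space of regular sections, with coordinates of height $P^{O(m)}$. It is nonzero on every geometric component of $D_i$. So on each component it is nonzero at one of a fixed finite set of algebraic points, where its value has height $P^{O(m)}$. Hence, for all but $O_m(1)$ of the eligible places, $\|s_W(1)\|_w=1$, and the section is integral with nonzero reduction on every component. By the Lang--Weil estimate, all but a proportion $O(1/q_w)$ of the points of $D_i$ modulo $w$ lie in the neighbourhood and are not zeros of the section. This proves \eqref{generic}.

Let $r=\dim V_\nu$, let $A$ be a constant, and put
\[
\varphi_j(W)=\log_PH_j(W)-j\tau_\nu\dim W+A\dim W(r-\dim W).
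\]
Let $\Phi_j=\min_W\varphi_j(W)$. Taking $W=0$ shows that $\Phi_j\le0$. We have $|\varphi_{j+1}-\varphi_j|\le C$, where $C$ is independent of $m$ and $A$. Choose $A>C$, and call $W$ \emph{critical} if $\varphi_j(W)\le\Phi_j+C$. If $W\ne W'$ were critical and of the same dimension, then \eqref{submod} would give
\[
2\Phi_j\le\varphi_j(W+W')+\varphi_j(W\cap W')\le\varphi_j(W)+\varphi_j(W')-2A<2\Phi_j .
\]
So there are at most $r+1$ critical subspaces. Each has $H_0(W)\le P^{O(m)}$.

With probability $1-o(1)$, then, \eqref{generic} holds for every critical $W$ throughout the next round. In that case \eqref{semistable} gives $\varphi_{j+1}(W)\ge\varphi_j(W)-o(1)$ for critical $W$. For all other $W$ we have $\varphi_{j+1}(W)\ge\Phi_j$. Since $\Phi_0\ge-o(1)$, it follows that $\Phi_m\ge-o(1)$ with probability $1-o(1)$. Applying this to lines proves the proposition.
\end{proof}

\begin{Prop}\label{points prop}
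There is a compact set $\cK\subset G(k_v)$, independent of $m$, with the following property. For all large $P$ there is $Z\subset G(k)\cap\cK$ such that $H_L(gx_0)\le TP^{O(1)}$ for all $g\in Z$, and the $T^{-\tau}$-neighbourhood of $Zx_0$ has measure at least $P^{-O(1)}$.
\end{Prop}

\begin{proof}
Let $-\sum_i\kappa_iD_i$ be the divisor of a right-invariant volume form, and put $\kappa=\sum_i\beta_i\kappa_i=-\beta(K_Y)$. On $\Gamma_i(w)$ the associated Haar measure is $q_w^{\kappa_i}$ times the standard measure, and it gives each coset $K_wg$ measure $O(1)$. So each coset is chosen with probability $O(q_w^{1-\kappa_i})$, once $w$ is chosen. A given family of cosets $(K_w\gamma_w)_{w\notin S}$ therefore occurs with probability $O_m(T^{-\kappa}(\log P)^{O(m)})$. Hence at least $T^\kappa/P$ different families come from adeles satisfying Proposition \ref{random prop}.

For each of these, Proposition \ref{red prop} provides $g\in G(k)$ with $K_wg=K_w\gamma_w$ for $w\notin S$. This element is bounded at the places of $S\setminus\{\ell\}$, and $\|g\|_\ell\le P^{O(1)}$. Let $Z$ be the set of these elements. Then $\#Z\ge T^\kappa/P$, and $Z$ lies in a fixed compact set $\cK\subset G(k_v)$.

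At the places of $S$, the local heights of $g\in Z$ with respect to the $D_i$ are $O(\log P)$. So $h_{D_i}(g)=\beta_i\log T+O(\log P)$, and by linearity
\begin{equation}\label{heights}
h_M(g)=\beta(M)\log T+O(\log P)
\end{equation}
for each $M\in\Pic(Y)$. This gives the bound for $H_L$. For the same reason, Proposition \ref{random prop} gives
\begin{equation}\label{cotangent}
H(\xi(g))\ge T^\tau P^{-O(1)}\qquad(0\ne\xi\in V_1).
\end{equation}

Cover $\cK$ by finitely many compact sets, each with \'etale coordinates $f_1,\dots,f_d$ of which the first $n$ come from $X$. Keep only the part of $Z$ in the set which contains the most points. Let $\rho_i=T^{-\tau}$ for $i\le n$, and $\rho_i=1$ for $i>n$. By \eqref{heights},
\[
H_\rho(T_gY)\ge T^{n\tau-\kappa}P^{-O(1)}.
\]

Let $\xi\in T_g^*Y$ be nonzero. If $\xi$ comes from $V_1$, then it is a combination of $df_1,\dots,df_n$, and \eqref{cotangent} gives $H_\rho(\xi)\asymp T^{-\tau}H(\xi)\ge P^{-O(1)}$. Otherwise $\xi(gu)\ne0$ for some $u$ in a fixed basis of $\fg_0$. The vector $gu$ is the value of a regular vector field on $Y$, and it is killed by $df_1,\dots,df_n$. So $H_\rho(gu)\ll1$, and the product formula gives $H_\rho(\xi)\gg1$.

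Proposition \ref{count prop} therefore applies with $\eps=O(1/m)$. It shows that every $\rho$-cluster in $Z$ has at most $T^{\kappa-n\tau}P^{O(1)}$ points. Hence $Zx_0$ contains at least $T^{n\tau}P^{-O(1)}$ points at mutual distance $\gg T^{-\tau}$, which gives the measure bound.
\end{proof}

\subsection{Translation by points of small height}
The measure in Proposition \ref{points prop} is $T^{-O(1/m)}$. We now pass from this to almost full measure. Let $\cG$ be the closure of $G(k)$ in $G(k_v)$.

\begin{Prop}\label{spread prop}
The subgroup $\cG$ is open. Given a compact set $\cK_1\subset\cG$ and $\eta>0$, there is $c>0$ with the following property. Let $T$ be large, and let $U\subset\cK_1$ have Haar measure at least $T^{-c}$. Then every point of $\cK_1$, outside a set of measure $O(T^{-c})$, is within $O(T^{-\tau})$ of $gU$ for some $g\in G(k)$ with $\|g\|_v\ll1$ and $H(g)\ll T^\eta$.
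\end{Prop}

\begin{proof}
Let $p\le\infty$ be the place of $\Q$ below $v$, and regard $G(k_v)$ as a Lie group over $\Q_p$. By the Jordan decomposition, its Lie algebra is spanned by nilpotent elements of $\fg$ and by the Lie algebras of $k$-tori. Every $k$-torus is the image of the multiplicative group of an \'etale $k$-algebra under a homomorphism $\psi$. So there are curves $a_1,\dots,a_s$ whose derivatives at $0$ form a basis, each of the form
\[
a(t)=\exp\Big(\frac{tu}{1+t\vartheta}\Big)\quad(u\text{ nilpotent},\ \vartheta\in\Q^\times)\qquad\text{or}\qquad a(t)=\psi(1+t\vartheta).
\]
They send small rational $t$ to $G(k)$, so $\cG$ is open.

After rescaling $t$, each curve is $a(t)=\exp b(t)$, where $b$ is small and analytic for $|t|_p\le3$ and its values span an abelian subalgebra $\fa$. For a nonzero linear form $\lambda$ on $\fa$, the derivative $\lambda b'$ is a nonzero rational function which vanishes at infinity. Hence $\lambda\mapsto\lambda b^{(j)}$ is injective for every $j\ge1$.

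Let $R$ be a large integer, a power of $p$ if $p$ is finite. If $p=\infty$, put $I=[0,1]$ and $I_R=\{0,1/R,\dots,(R-1)/R\}$. Otherwise put $I=\Z_p$ and $I_R=\{0,1,\dots,R-1\}$. Let $\mathbf e$ be the standard character of $\Q_p$. We claim that for every $C$ there is $c_1>0$ such that
\begin{equation}\label{weyl}
\frac1R\sum_{t\in I_R}\mathbf e(\lambda b(t))=\int_I\mathbf e(\lambda b(t))\,dt+O(R^{-c_1})\qquad(|\lambda|_p\le R^C).
\end{equation}
This is clear for $|\lambda|_p\le R^{0.8}$. For larger $\lambda$ we show that the average over every translate $I_R+t_0$ with $|t_0|_p\le1/R$ is small. That is enough, since the integral is a mean of such averages.

Divide the translate into progressions $t+zx$, $0\le x<N$, with $N\asymp R^{0.9}$. Here $z=1/R$ if $p=\infty$, and otherwise $z$ is a power of $p$ with $z\asymp R^{0.1}$. On each progression the phase agrees, up to $O(1/R)$, with a Taylor polynomial in $x$ of bounded degree. Its coefficients are $\zeta_j=\lambda b^{(j)}(t)z^j/j!$. If $p=\infty$, choose $j\ge2$ with $R^{-1.2}<|\lambda z^j|_p\le R^{-0.2}$. Otherwise choose $j\ge1$ with $R^{0.3}\ll|\lambda z^j|_p\ll R^{0.4}$.

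The rational function $\lambda b^{(j)}$ has a fixed denominator, and its numerator has bounded degree and size $\asymp|\lambda|_p$. So it is at least $|\lambda|_pR^{-0.1}$ in absolute value outside $O(1)$ discs of radius $O(R^{-c_2})$, for some $0<c_2<0.1$. These discs contain a proportion $O(R^{-c_2})$ of the starting points $t$. For the other progressions, $R^{-1.3}\ll|\zeta_j|\ll R^{-0.2}$ in the real case. In the $p$-adic case, the denominator of $\zeta_j$ modulo $\Z_p$ is $\gg R^{0.2}$ and $\ll R^{0.4}$. In both cases $q\zeta_j$ is at distance $\gg R^{1/2}N^{-j}$ from $0$ in $\R/\Z$, for all $1\le q\le R^{0.1}$. Weyl's inequality, in the form \cite[Proposition 4.3]{GT}, now saves a power of $R$ on each of these progressions. This proves \eqref{weyl}.

Take $R\asymp T^{\eta'}$, with $\eta'>0$ so small that the products $a_1(t_1)\cdots a_s(t_s)$ with $t_i\in I_R$ have height $O(T^\eta)$. Let $\mathcal A_i$ and $\mathcal B_i$ be the operators on $L^2(G(k_v))$ which average left translation by $a_i(t)$ over $I_R$ and over $I$ respectively. Choose $0\le F\le1$ equal to $1$ on $U$, supported within $T^{-\tau}$ of $U$, and with Lipschitz constant $O(T^{C_0})$ for some $C_0$. Our operators preserve the properties of being bounded, having bounded support, and having Lipschitz constant $O(T^{C_0})$.

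Decompose such a function spectrally under the abelian group $\fa$, or under a small lattice in $\fa$ containing $b(I)$ if $p$ is finite. Translation by elements of size $O(T^{-C_0-1})$ changes the function by $O(1/T)$. So its part with frequencies $|\lambda|_p>T^{C_0+1}$ has norm $O(1/T)$. On the remaining part we use \eqref{weyl}. Replacing one operator at a time, we obtain
\[
\|\mathcal A_1\cdots\mathcal A_sF-\mathcal B_1\cdots\mathcal B_sF\|_2\ll T^{-2c}
\]
for some $c>0$ which does not depend on $U$.

The operator $\mathcal B_1\cdots\mathcal B_s$ is convolution with a measure which dominates a multiple of Haar measure on a nonempty open subset of $\cG$. Cover $\cK_1$ by finitely many small sets; one of them meets $U$ in measure $\gg T^{-c}$. It follows that $\mathcal B_1\cdots\mathcal B_sF\gg T^{-c}$ on one of a fixed finite list of nonempty open subsets of $\cG$. By Chebyshev's inequality, $\mathcal A_1\cdots\mathcal A_sF$ is positive on this open set outside a set of measure $O(T^{-2c})$. Finitely many translates of the open set by $G(k)$ cover $\cK_1$, and the proposition follows.
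\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
The orbits of $\cG$ in $X^\circ(k_v)$ are open, and hence also closed. Up to a null set, the closure of $X(k)$ is therefore a countable union of orbits $\cG x_0$ with $x_0\in X^\circ(k)$. It is enough to treat one such orbit.

Let $\eta>0$. Let $\cK_1\subset\cG$ be any compact set containing a neighbourhood of $\cK\cap\cG$, and let $c$ be given by Proposition \ref{spread prop}. Choose $m$ so large that the factors $P^{O(1)}$ in Proposition \ref{points prop} are at most $T^{\min(\eta,c/2)}$. Let $U$ be the set of $g\in\cK_1$ for which $gx_0$ is within $T^{-\tau}$ of $Zx_0$. The orbit map is a submersion, so $U$ has measure $\gg T^{-c/2}$.

A multiple of $L$ is a difference of two very ample $G$-linearized bundles. Therefore $H_L(gy)\ll H(g)^{O(1)}H_L(y)$ for $g\in G(k)$ and $y\in X(k)$. So by Proposition \ref{spread prop}, for every $g\in\cK_1$ outside a set of measure $O(T^{-c})$ there is $y\in X(k)$ with
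\[
H_L(y)\ll T^{1+O(\eta)},\qquad\delta_v(gx_0,y)\ll T^{-\tau}.
\]
Let $P$ run through the powers of $2$. By the Borel--Cantelli lemma, almost every $g\in\cK_1$ has such a point $y$ for all large $T=P^m$. Consecutive values of $T$ have bounded ratio, so the same holds for all large real $T$.

Now exhaust $\cG$ by compact sets, let $\eta\to0$, and choose $\alpha$ so that $\tau\to\sigma(X,L)$. This proves the second assertion of the theorem. It implies that $\omega_v\ge\sigma(X,L)$ almost everywhere on the orbit, and Theorem \ref{thm1} gives equality. \qed

\subsection{Proof of Corollary \ref{cor}}
If $\sigma(X,L)>0$, then \cite[Theorem 1.1]{CP} applied to the foliation $T_X$ shows that $X$ is geometrically rationally connected. This proves (1).

In (2), the Harder--Narasimhan filtration of $T_X$ for any $\alpha\in\cM$ is $G$-invariant, by uniqueness. By irreducibility it is trivial. So $\mu_{\min}(\alpha)=\alpha(-K_X)/n$ for every $\alpha$. Since $X$ is unirational we have $a(X,L)>0$, and (2) follows.

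In (3) we have $L=-K_X$, so taking $Q=T_X$ in \eqref{sigma} gives $\sigma(X,L)\le1/2$. The pencils of planes through the two lines define a birational morphism from $X$ to the Weil restriction $X_1=R_{E/k}\p^1$, where $E$ is a quadratic \'etale algebra. The surface $X_1$ is homogeneous under $R_{E/k}\mathrm{SL}_2$ with connected stabilizers, and $X_1(k)$ is dense in $X_1(k_v)$. Geometrically it is $\p^1\times\p^1$, and the diagonal class shows that $\sigma(X_1,-K_{X_1})=1/2$. Away from the exceptional curves the morphism is an isomorphism, and $H_{-K_X}\ll H_{-K_{X_1}}$. Theorem \ref{thm2} for $X_1$ therefore gives $\omega_v\ge1/2$ almost everywhere on $X(k_v)$, and Theorem \ref{thm1} gives equality. On the Fermat surface one takes the line $x_0+\zeta x_1=x_2+\zeta x_3=0$ and its conjugate, where $\zeta$ is a primitive cube root of unity. \qed

\end{document}
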